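\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{mdframed}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\dens}[1]{\lVert #1\rVert}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\fil}{fill}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\peel}{peel}
\DeclareMathOperator{\defect}{def}

\title{On the Exponential Advantage of Randomness for\\ Locally Checkable Problems on Regular Trees}
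\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On bounded-degree trees, the randomized \LOCAL{} complexity of a locally checkable labeling (LCL) problem is either $O(\log\log n)$ or $\Omega(\log n)$. Only for problems of the first kind can randomness give an exponential speedup. Which problems these are has been open even for problems with two labels.

We show that the answer is governed by what constant-round algorithms can do \emph{approximately}. For all problems in the edge labeling formalism on regular and biregular trees of maximum degree $\Delta$, we prove the following.
\begin{itemize}
\item A problem can be solved in $O(\log\log n)$ rounds if and only if constant-round algorithms can produce, with arbitrarily small local error, solutions that can absorb the change of a label within bounded distance.
\item Suppose that some constant-round algorithm, \emph{however large its radius}, has local error at most $\Delta^{-C}$, where $C$ is an absolute constant. Then the problem can be solved at all nodes in $O(\log\log n)$ rounds if each node may deviate from its constraint in one label. If there is no such algorithm, the problem requires $\Omega(\log n)$ rounds. The loss of one label is necessary.
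\item With a constant number of labels, an explicit and decidable criterion classifies every problem up to $O(\sqrt{\Delta\log\Delta})$ labels per node. For binary labeling problems, it is a condition on convex polygons in the plane.
\end{itemize}
\end{abstract}

\section{Introduction and Related Work}

Locally checkable labelings \cite{NS95} are problems on bounded-degree graphs whose solutions are specified by finitely many allowed local configurations. Their possible complexities on trees are by now known. Much less is known about how to tell the complexity of a given problem, and in particular about how to tell whether randomness is useful for it.

\subparagraph{Randomness on Trees.}
Sinkless orientation takes $\Theta(\log n)$ rounds deterministically and $\Theta(\log\log n)$ rounds with randomness \cite{BFH16,CKP19,GS17}. On trees, this is the only form that a randomized speedup can take. Moreover, every sublogarithmic randomized algorithm can be accelerated to $O(\log\log n)$ rounds with the Lov\'asz Local Lemma (LLL) \cite{CP19,CHLPU20}; see \cite{GRB22} for the complete landscape. Brandt, Kuhn, and Parsaeian \cite{BKP25} put forward the following question.

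\begin{mdframed}
\centering
Which LCL problems on trees have randomized complexity $O(\log\log n)$,\\ and which require $\Omega(\log n)$ rounds even with randomness?
\end{mdframed}

\subparagraph{Binary Labeling Problems.}
Balliu et al.\ \cite{BBE20} determined the deterministic complexity of all problems with two edge labels, and left the randomized case as their main open question. For two-colorings of the edges of a regular graph, the question is settled in \cite{BKP25}. For edge orientations, \cite{BKP25} gives an answer up to changing the allowed outdegrees by $O(\sqrt{\Delta\log\Delta})$. The upper bound there applies the LLL to a one-round algorithm, and the lower bound uses the cuts of random regular graphs. We are not aware of a comparable result for all binary labeling problems, or for more labels.

\subparagraph{Constant-Round Approximation.}
A separate line of work studies randomized algorithms that run for a constant number of rounds and may fail at a small fraction of the nodes. They are also known as block factors of i.i.d. There are powerful methods for constructing them \cite{HW18,CGHV15,AMS23} and for proving that they do not exist \cite{GS17b,RV17,BS18}. Their relation to the \LOCAL{} model on trees is studied in \cite{BCG22}.

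Such algorithms do not directly give exact solutions. The LLL removes the errors of an $R$-round algorithm if the local error probability is at most $\Delta^{-CR}$. An approximation algorithm, however, may need $\poly(1/\eps)$ or more rounds to reach error $\eps$, and then it never comes close to this condition. Our main technical result removes the dependence on $R$.

\subsection{Our Contributions}

We use the edge labeling formalism \cite{Bra19,BBE20}. A problem $\Pi=(d,\delta,\Sigma,\cW,\cB)$ asks to label the edges of a properly two-colored tree with labels from $\Sigma$. The multiset of labels at a white node of degree $d$ must lie in $\cW$, and the multiset at a black node of degree $\delta$ must lie in $\cB$. Problems on $d$-regular trees are the case $\delta=2$, in which the black nodes represent the edges. We write $\Delta=\max\{d,\delta\}$, and $\T$ for the infinite $(d,\delta)$-biregular tree. A \emph{local rule} is a constant-round randomized algorithm on $\T$. Its \emph{error} is the largest probability with which a node violates its constraint. Formal definitions are in Section~\ref{sec:model}.

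\subparagraph{An Exact Characterization.}
For adjacent nodes $u,v$, the \emph{branch} $\T(u,v)$ is the component of $v$ after deleting the edge $\{u,v\}$. We call a labeling flexible if a branch can absorb a new label on this edge within bounded distance.

\begin{definition}[Flexibility]\label{def:flex}
Let $\emptyset\ne\Sigma'\subseteq\Sigma$ and let $\ell\ge1$ be an integer. Call a node \emph{good} if it satisfies its constraint and all its edges have labels in $\Sigma'$. A labeling of $\T$ is \emph{$(\Sigma',\ell)$-flexible at $v$} if the following holds.
\begin{itemize}
\item All nodes within distance $\ell$ of $v$ are good.
\item Let $u$ be a neighbor of $v$, let $\sigma\in\Sigma'$, and let $U$ be the set of nodes of $\T(u,v)$ within distance $\ell$ of $v$. One can give $\{u,v\}$ the label $\sigma$ and relabel edges with both endpoints in $U$ so that all nodes of $U$ are good.
\end{itemize}
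\end{definition}

For example, a proper vertex coloring that leaves one color unused is flexible. A vertex can take any color, and its children of that color switch to the unused one.

\begin{theorem}\label{thm:main}
For every problem $\Pi$, the following statements are equivalent.
\begin{enumerate}[(a)]
\item $\Pi$ can be solved on trees in $O(\log\log n)$ randomized rounds.
\item The randomized complexity of $\Pi$ on trees is not $\Omega(\log n)$.
\item There are $\Sigma'$ and $\ell$ such that, for every $\eps>0$, the output of some local rule is $(\Sigma',\ell)$-flexible at each node with probability at least $1-\eps$.
\item There are $\Sigma'$, $\ell$, and a local rule whose output is $(\Sigma',\ell)$-flexible at each node with probability at least $1-\Delta^{-250\ell}$.
\end{enumerate}
\end{theorem}

Conditions (c) and (d) only concern the distribution of the output in a ball of radius $\ell+1$. They do not restrict the radius of the rule, or the way in which its output depends on the random bits. We have not optimized the constant $250$.

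\subparagraph{A Dichotomy up to One Label.}
Flexibility comes for free with a minimal amount of slack. For an integer $\theta\ge0$, the \emph{$\theta$-smoothing} $\Pi_\theta$ is the problem in which a white node is satisfied if changing at most $\theta$ of its labels gives a member of $\cW$. The black constraint is unchanged. This extends the smoothing of orientation problems in \cite{BKP25}.

\begin{corollary}\label{cor:one}
If $\Pi$ has a local rule of error at most $\Delta^{-253}$, then $\Pi_1$ can be solved on trees in $O(\log\log n)$ randomized rounds. Otherwise, $\Pi$ requires $\Omega(\log n)$ randomized rounds.
\end{corollary}

Up to one label per node, the class of sublogarithmic problems is therefore the class of problems that can be approximated in constant time. This holds for every degree. As an example, consider the problem of \cite{BKP25} in which each node needs outdegree at most $a$ or indegree at most $b$. If it can be approximated, then the problem with parameters $(a+1,b+1)$ can be solved exactly in $O(\log\log n)$ rounds. If not, then the problem with parameters $(a,b)$ requires $\Omega(\log n)$ rounds.

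One cannot replace $\Pi_1$ by $\Pi$. Perfect matching on the $d$-regular tree, $d\ge3$, has local rules of arbitrarily small error \cite{LN11}. But a change of one label forces changes along an infinite path, so no labeling is flexible and the problem requires $\Omega(\log n)$ rounds.

The characterization also gives solutions on graphs with cycles, where even their existence is not obvious.

\begin{corollary}\label{cor:girth}
If $\Pi$ satisfies the conditions of Theorem~\ref{thm:main}, then there is a constant $g$ such that $\Pi$ can be solved in $\poly\log\log n$ randomized rounds on all graphs of girth at least $g$.
\end{corollary}

To prove Theorem~\ref{thm:main}, we enclose the errors of a local rule in a set $X$ whose components are far apart. We then solve the problem from scratch inside $X$ and use flexibility to absorb the changes on the boundary. The components of $X$ need not be finite, and the process that grows $X$ can have long chain reactions. We handle the chain reactions by first running a more aggressive growth process for some time. Afterwards, a chain reaction needs a rare event at every second step, and these events take place in disjoint branches. An entropy inequality shows that $X$ is thin enough to be dismantled in $O(\log\log n)$ rake-and-compress steps.

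Several ingredients have earlier counterparts. Enlarging a small exceptional set and recoloring it is a classical method for random graphs, due to {\L}uczak \cite{Luc91}. That sparse factors of i.i.d.\ have average degree at most $2+o(1)$ was shown by Rahman \cite{Rah16}. Rake-and-compress \cite{MR89} is the standard tool for LCLs on trees \cite{CP19}. Chang et al.\ \cite{CHLPU20} also stabilize a contagion process without simulating it to its end, but they need an LLL condition that couples probability and radius. Finally, flexibility is related to local mending \cite{BHM22}. Mending is a property of all partial solutions, whereas we only need one distribution of solutions.

\subparagraph{An Explicit Criterion.}
For large degrees, we can say which problems can be approximated. It suffices to consider the following one-round algorithms, in which each white node announces a target configuration and the black nodes choose the labels. We identify a multiset with its vector of multiplicities, and we let $\dist(x,y)=\frac12\lVert x-y\rVert_1$.

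\begin{definition}[Defect]
A \emph{strategy} consists of a distribution $\mu$ on $\cW$ and a randomized map from tuples $(\tau_1,\dots,\tau_\delta)\in\cW^\delta$ to tuples of labels $(\sigma_1,\dots,\sigma_\delta)$ whose multiset is in $\cB$. The map must commute with permutations of the coordinates. Let $x_\tau$ be the distribution of $\sigma_1$ when $\tau_1=\tau$ and $\tau_2,\dots,\tau_\delta$ are drawn independently from $\mu$. The \emph{defect} $\defect(\Pi)$ is the infimum, over all strategies, of $\max_{\tau:\mu(\tau)>0}\dist(d\,x_\tau,\tau)$.
\end{definition}

For a fixed $\mu$, this is a linear program. The defect itself is first-order definable over the reals, so it is computable. Let $\theta^*(\Pi)$ be the smallest $\theta$ for which $\Pi_\theta$ can be solved in $O(\log\log n)$ randomized rounds. For every smaller $\theta$, the problem $\Pi_\theta$ requires $\Omega(\log n)$ rounds.

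\begin{theorem}\label{thm:explicit}
For every problem $\Pi$, and with an absolute implied constant,
\[
\bigl|\theta^*(\Pi)-\defect(\Pi)\bigr|=O\Bigl(\sqrt{d\,(|\Sigma|\log d+\log\delta)}\Bigr).
\]
\end{theorem}

A binary labeling problem is given by the sets $W\subseteq\{0,\dots,d\}$ and $B\subseteq\{0,\dots,\delta\}$ of allowed numbers of red edges. Let $P_k$ be the convex hull of the integer points $(i,j)\in[0,k]\times[0,\delta-k]$ with $i+j\in B$. For $p\in[0,1]$, define the Minkowski sum
\[
P(p)=\sum_{k=0}^{\delta}\binom{\delta}{k}p^k(1-p)^{\delta-k}P_k .
\]

\begin{corollary}\label{cor:binary}
The defect of a binary labeling problem is the infimum of all $\theta$ for which there are $p\in[0,1]$ and reals $a,b$, both within distance $\theta$ of $W$, such that $\frac{\delta}{d}\bigl(pa,(1-p)b\bigr)\in P(p)$. This determines $\theta^*(\Pi)$ up to $O(\sqrt{d\log\Delta})$.
\end{corollary}

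For orientations we have $\delta=2$ and $B=\{1\}$. If $d/2$ lies between consecutive elements $w<w'$ of $W$, the formula gives the defect $\frac12\max\{0,w'-w-d/2\}$. This is the threshold found in \cite{BKP25}, and the strategies above generalize the one-round algorithm used there.

\section{Model and Definitions}\label{sec:model}

\subparagraph{Problems and Communication Model.}
We assume that $d,\delta\ge2$ and that $\cW$ and $\cB$ are nonempty. An input is a properly two-colored $n$-node tree (a graph in Corollary~\ref{cor:girth}) with white degrees at most $d$ and black degrees at most $\delta$. Nodes of smaller degree are unconstrained. In the \LOCAL{} model \cite{Lin92}, the nodes know $n$, have unique identifiers from $\{1,\dots,\poly(n)\}$, and exchange messages of any size with their neighbors in synchronous rounds. A randomized algorithm must succeed with probability at least $1-1/n$. Constants in round complexities may depend on $\Pi$.

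We regard an input tree as a subtree of $\T$. Each node simulates the missing branches attached to it, so that an algorithm for $\T$ can be run on the input. We often use that a ball of radius $k$ in $\T$ has at most $\Delta^{k+1}$ nodes.

\subparagraph{Local Rules and Densities.}
Every node of $\T$ gets an independent uniform \emph{seed} in $[0,1]$. A \emph{local rule of radius $R$} is a measurable map from seeds to edge labelings such that the label of an edge only depends on the seeds within distance $R$ of its endpoints. The map must commute with the color-preserving automorphisms of $\T$. A \emph{factor set} is a random set of nodes that is a measurable function of the seeds and commutes with these automorphisms. It is a \emph{local set of radius $r$} if the membership of a node only depends on the seeds within distance $r$.

Let $S$ be a factor set that contains a white node with probability $\alpha_1$ and a black node with probability $\alpha_2$. We define
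\[
\dens{S}=\frac{\alpha_1}{d}+\frac{\alpha_2}{\delta},\qquad e(S)=\Pr[\text{both endpoints of a given edge are in }S].
\]
Finite $(d,\delta)$-biregular graphs of arbitrarily large girth exist, and a local set can be evaluated on them. There, $\dens S$ and $e(S)$ are the expected numbers of nodes and of induced edges of $S$, divided by the total number of edges. Every factor set is a limit of local sets, in the sense that the probability of disagreement at a node tends to $0$. Counting arguments that involve only bounded distances therefore apply to these densities. This is the mass-transport principle.

\subparagraph{Known Results.}
We use the following two facts.
\begin{itemize}
\item \emph{Gap theorem} \cite{CP19,CHLPU20}. An LCL problem with randomized complexity $o(\log n)$ on bounded-degree trees has randomized complexity $O(\log\log n)$.
\item \emph{Distributed LLL} \cite{FG17,RG20}. There is an absolute constant $\lambda$ with the following property. If the bad events have dependency degree at most $D$, for a constant $D\ge2$, and each has probability at most $D^{-\lambda}$, then an assignment that avoids all of them can be found in $\poly\log\log n$ randomized rounds.
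\end{itemize}
The next lemma is the first step of the speedup argument of \cite{CP19}.

\begin{lemma}\label{lem:rules}
Suppose that the randomized complexity of $\Pi$ is not $\Omega(\log n)$. Then for every $C>0$, there are arbitrarily large $R$ for which $\Pi$ has a local rule of radius $R$ and error at most $\Delta^{-CR}$.
\end{lemma}
\begin{proof}
For infinitely many $n$, there is an algorithm that uses fewer than $R=\lfloor\log_\Delta n/(C+3)\rfloor$ rounds. We run it on $\T$. The seed of a node provides its random bits and a uniform identifier from $\{1,\dots,n\}$, and ports are ordered by identifiers. Each edge takes the label computed by its white endpoint, or a default label if that endpoint sees two equal identifiers.

Whether a node is satisfied depends on its ball of radius $R+1$. If the identifiers in this ball are distinct, the ball is part of an $n$-node input. The error is thus at most $(\Delta^{2R+4}+1)/n$, which is at most $\Delta^{-CR}$ for large $R$.
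\end{proof}

\subparagraph{Entropy Inequalities.}
We write $\Ent$ for entropy and $I$ for mutual information, both with natural logarithms. The following is a form of the edge-vertex entropy inequality \cite{Bow10,BS18,BGH19,CHV20}. We include a proof because we need it for biregular graphs.

\begin{lemma}\label{lem:entropy}
Let $G$ be a finite graph of girth greater than $2R+1$ with independent seeds on its nodes. For each node $v$, let $Y_v$ be a finite-valued function of the seeds within distance $R$ of $v$. Then
\[
\sum_{\{u,v\}\in E(G)}I(Y_u;Y_v)\le\sum_{v\in V(G)}\Ent(Y_v).
\]
\end{lemma}
\begin{proof}
Order the nodes, let $Z_w$ be the seed of $w$, and let $h_w(Y)=I(Y;Z_w\mid Z_{<w})$. By the chain rule, $\Ent(Y)=\sum_wh_w(Y)$. Since $h_w(Y_u,Y_v)\ge\max\{h_w(Y_u),h_w(Y_v)\}$, we get
\[
I(Y_u;Y_v)\le\sum_w\min\{h_w(Y_u),h_w(Y_v)\}.
\]
Fix $w$. We have $h_w(Y_v)=0$ unless $v$ is within distance $R$ of $w$, and these nodes induce a tree. Charge each edge of this tree to its endpoint that is farther from $w$. The sum of the minima over all edges is then at most $\sum_vh_w(Y_v)$. Summing over $w$ proves the lemma.
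\end{proof}

As in \cite{Rah16}, it follows that sparse sets span hardly more edges than they have nodes.

\begin{lemma}\label{lem:sparse}
Let $0<\eta\le1$. Every factor set $S$ with $\dens S\le\Delta^{-8/\eta-1}$ satisfies $e(S)\le(1+\eta)\dens S$.
\end{lemma}
\begin{proof}
Let $q=e(S)$, $\alpha=\max\{\alpha_1,\alpha_2\}$, and $c=1+\ln\Delta$. We may assume that $q>\dens S$. Then $\alpha>0$ and $\alpha_1,\alpha_2\ge q\ge\alpha/\Delta$. Since $\alpha\le\Delta\dens S$, the number $\Lambda=\ln(1/\alpha)$ is at least $3c/\eta$.

Let $Y_1,Y_2$ be the indicators of $S$ at the white and the black endpoint of an edge. Lemma~\ref{lem:entropy} gives $I(Y_1;Y_2)\le\Ent(Y_1)/d+\Ent(Y_2)/\delta$ for local sets, and the inequality passes to limits. On the other hand,
\[
I(Y_1;Y_2)\ge q\ln\frac{q}{\alpha_1\alpha_2}-q\ge q(\Lambda-c),
\qquad
\Ent(Y_i)\le\alpha_i\Bigl(\ln\frac1{\alpha_i}+1\Bigr)\le\alpha_i(\Lambda+c).
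\]
Hence $q\le\frac{\Lambda+c}{\Lambda-c}\dens S\le(1+\eta)\dens S$.
\end{proof}

\section{Enclosing the Errors of a Local Rule}\label{sec:enclose}

Throughout this section, we fix an integer $L\ge4$. We use three operations on a set $S$ of nodes.
\begin{itemize}
\item $\fil_k(S)$ is the union of $S$ and all paths of length at most $k$ with both endpoints in $S$.
\item $\hull(S)=\bigcup_{t\ge0}\fil_{2L}^t(S)$ is the smallest superset of $S$ that is closed under $\fil_{2L}$.
\item $\peel(S)$ is obtained from $S$ by removing all nodes of degree at most $1$ and all nodes that lie on a path of $L$ nodes of degree $2$. Here, degrees refer to the forest induced by $S$.
\end{itemize}
Our goal is the following lemma. Its hypothesis does not involve the radius of $F_0$.

\begin{lemma}\label{lem:enclose}
Let $F_0$ be a local set that contains each node with probability at most $\Delta^{-53L}$. Given a parameter $n$, one can compute a set $X\supseteq F_0$ in $o(\log n)$ randomized rounds on $\T$ such that the following holds for some $m=O(\log\log n)$. For every node $v$, with probability at least $1-n^{-3}$,
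\begin{equation}\label{eq:enclose}
v\notin\fil_L(X)\setminus X\qquad\text{and}\qquad v\notin\peel^m(X).
\end{equation}
\end{lemma}

We mark every node independently with probability $\Delta^{-53L}$, using a part of its seed that $F_0$ does not use. Let $F$ be the union of $F_0$ and the marked nodes, and let $r$ be the radius of $F$. For a parameter $t\ge1$ that is chosen later, we define
\[
H_i=\fil_{2L}^i(F),\qquad H=\hull(F),\qquad X_j=\fil_L^j(H_t).
\]
The algorithm will output one of the sets $X_j$. All of them lie between $F$ and $H$. We first study $H$, which is only used in the analysis.

\begin{lemma}\label{lem:hull}
We have $\dens H\le\Delta^{-48L-1}$.
\end{lemma}
\begin{proof}
On a finite graph of large girth, build $H_i$ from $F$ by inserting the paths one at a time. On each path, a maximal run of $k\le2L-1$ new nodes adds at least $k+1$ induced edges. Hence
\begin{equation}\label{eq:edges}
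e(H_i)\ge\Bigl(1+\frac1{2L}\Bigr)\bigl(\dens{H_i}-\dens F\bigr).
\end{equation}
We show by induction that $\dens{H_i}\le4L\dens F$. Suppose that this holds for $i$. As $\dens F\le2\Delta^{-53L}$, we get
\[
\dens{H_{i+1}}\le\Delta^{2L+1}\dens{H_i}\le8L\,\Delta^{-51L+1}\le\Delta^{-48L-1}.
\]
Lemma~\ref{lem:sparse} gives $e(H_{i+1})\le(1+\frac1{6L})\dens{H_{i+1}}$. Together with \eqref{eq:edges}, this yields $\dens{H_{i+1}}\le(3L+\frac32)\dens F\le4L\dens F$. The lemma follows by letting $i\to\infty$.
\end{proof}

\subparagraph{Peeling Terminates Quickly.}
The obstacles to peeling are subdivided binary trees. We root each branch $\T(u,w)$ at $w$. A \emph{fork of depth $0$ at $(u,w)$} is the node $w$. A \emph{fork of depth $k+1$ at $(u,w)$} consists of a downward path with at most $L$ nodes from $w$ to a node $x$, together with forks of depth $k$ at $(x,w_1)$ and $(x,w_2)$, for two distinct children $w_1,w_2$ of $x$. We call $x$ the \emph{first branching node}. Unfolding the definition $j$ times gives $2^j$ \emph{subforks of level $j$}. An \emph{infinite fork} continues this recursion forever.

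\begin{lemma}\label{lem:survive}
If $u,w\in\peel^{kL}(S)$ are adjacent, then $S$ contains a fork of depth $k$ at $(u,w)$.
\end{lemma}
\begin{proof}
The case $k=0$ is clear. Let $u,w\in\peel^{(k+1)L}(S)$ and $K=\peel^{kL}(S)$. Starting from $w$, we walk downward in $K$ as long as the current node has degree $2$ in $K$. If the first $L$ nodes all have degree $2$, then the next peeling step removes $w$. If the walk stops at a node of degree $1$ among its first $L$ nodes, then $w$ is removed within $L$ steps. Neither is possible. So the walk reaches, among its first $L$ nodes, a node with two children in $K$. We apply the induction hypothesis to both children.
\end{proof}

\begin{lemma}\label{lem:forks}
There is a constant $k_0$ such that, for all $j>r$ and all adjacent $u,w$, the probability that $H$ contains a fork of depth $k_0+j$ at $(u,w)$ is at most $2^{-2^j}$.
\end{lemma}
\begin{proof}
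Let $H(u,w)=\hull\bigl((F\cap\T(u,w))\cup\{u\}\bigr)$. Every path that enters $\T(u,w)$ passes through $u$. The union of $H(u,w)$ and the complement of $\T(u,w)$ is therefore closed under $\fil_{2L}$. It contains $F$, and so $H\cap\T(u,w)\subseteq H(u,w)$. For the same reason,
\begin{equation}\label{eq:nested}
H(u,w)\cap\T(x,y)\subseteq H(x,y)\qquad\text{for every branch }\T(x,y)\subseteq\T(u,w).
\end{equation}
Let $A_k(u,w)$ be the event that $H(u,w)$ contains a fork of depth $k$ at $(u,w)$. This event is determined by $F\cap\T(u,w)$. Let $p_k$ be its largest probability over the two possible colors of $w$. It suffices to bound $p_k$.

We first show that $p_k\to0$. If not, then by K\H{o}nig's lemma, some $H(u,w)$ contains an infinite fork with positive probability. Independently of this event, $u$ is marked with positive probability, and then $H\supseteq H(u,w)$. Let $Y$ be the union of all infinite forks in $H$, each taken from its first branching node downward. Then $Y$ is a factor set with $0<\dens Y\le\dens H$.

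Every node of $Y$ has degree at least $2$ in $Y$, and every path of nodes of degree $2$ has at most $2L-1$ nodes. Let $D$ be the sum of the degrees of the nodes of degree at least $3$, normalized like $\dens Y$. Counting these nodes and the paths between them gives
\[
\dens Y\le\frac D3+(2L-1)\frac D2<LD,\qquad e(Y)-\dens Y\ge\frac D6>\frac{\dens Y}{6L}.
\]
This contradicts Lemmas~\ref{lem:sparse} and~\ref{lem:hull}. Hence $p_k\to0$, and we fix $k_0$ with $p_{k_0}\le(2\Delta^{L+2})^{-2^{r+1}}$.

Now consider a fork of depth $k_0+j$ in $H(u,w)$. There are at most $\Delta^{(L+2)2^j}$ choices for the edges at which its subforks of levels $1,\dots,j$ are attached. Fix such a choice. Below each subfork of level $j-r-1$, select one subfork of level $j$. By \eqref{eq:nested}, the event $A_{k_0}$ holds at each of the $2^{j-r-1}$ selected edges. The corresponding branches are at pairwise distance greater than $2r$, so these events are independent. Therefore
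\[
p_{k_0+j}\le\Delta^{(L+2)2^j}\,p_{k_0}^{\,2^{j-r-1}}\le2^{-2^j}.\qedhere
\]
\end{proof}

\subparagraph{Filling Terminates Quickly.}
We next show that the $t$ preliminary steps with $\fil_{2L}$ make the process $X_0,X_1,\dots$ converge at an arbitrarily high exponential rate.

\begin{lemma}\label{lem:late}
For every $C>0$, there is a choice of $t$ such that $\Pr[v\in X_j\setminus X_{j-1}]\le\Delta^{-Cj}$ for all nodes $v$ and all $j\ge4r+4$.
\end{lemma}
\begin{proof}
For adjacent nodes $z,y$, let $F'=F\cap\T(z,y)$. We call $(z,y)$ \emph{late} if $y\in\hull(F')\setminus\fil_{2L}^{t-1}(F')$. This event is determined by $F'$, and it decreases to the empty event as $t\to\infty$. Its probability is thus at most some $\eps_t$ with $\eps_t\to0$.

Suppose that $v\in X_j\setminus X_{j-1}$. We construct paths $P_j,\dots,P_1$ of length at most $L$ such that $P_i$ has both endpoints in $X_{i-1}$ and no interior node in $X_{i-1}$. Set $x_{j+1}=v$. Given $x_{i+1}\in X_i\setminus X_{i-1}$, let $P_i$ be such a path with $x_{i+1}$ in its interior. If $i\ge2$, one of its endpoints is not in $X_{i-2}$, as otherwise $P_i$ would have been filled earlier. We call this endpoint $x_i$ and the other one $y_i$. For $i=1$, we name the endpoints arbitrarily. Let $z_i$ be the neighbor of $y_i$ on $P_i$.

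Since $P_i\subseteq X_i$, the interior of $P_{i+1}$ is disjoint from $P_i$. So $P_{i+1}$ leaves $P_i$ at $x_{i+1}$ in a third direction. It follows that $x_1,\dots,x_{j+1}$ are distinct and lie in this order on one path of $\T$, and that the branch $\T(z_i,y_i)$ hangs off this path at $x_{i+1}$. In particular, the branches with indices $i$ and $i'$ are at distance at least $|i-i'|$.

We claim that for every $i<j$, one of $(z_i,y_i)$ and $(z_{i+1},y_{i+1})$ is late. The path from $y_i$ to $y_{i+1}$ has length at most $2L$, and it contains the node $x_{i+1}\notin X_0=H_t$. So there is an $h\in\{i,i+1\}$ with $y_h\notin H_{t-1}$. With $F'=F\cap\T(z_h,y_h)$, monotonicity gives $y_h\notin\fil_{2L}^{t-1}(F')$. On the other hand, $y_h\in X_{h-1}$ and $z_h\notin X_{h-1}$. Every path that is filled on the way from $F$ to $X_{h-1}$ thus avoids $z_h$. Each such path lies inside $\T(z_h,y_h)$ or is disjoint from it. Hence $y_h\in\hull(F')$, which proves the claim.

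Split the indices into blocks of length $2r+2$, and select a late index among the first two of each complete block. The selected branches are at pairwise distance greater than $2r$. For a fixed choice of paths and indices, their late events are therefore independent. Given $x_{i+1}$, there are at most $\Delta^{2L+2}$ choices for $(x_i,y_i)$, and there are at most $2^j$ choices of indices. A union bound gives
\[
\Pr[v\in X_j\setminus X_{j-1}]\le\bigl(2\Delta^{2L+2}\bigr)^j\,\eps_t^{\lfloor j/(2r+2)\rfloor}\le\Bigl(2\Delta^{2L+2}\,\eps_t^{1/(4r+4)}\Bigr)^j .
\]
As $r$ and $L$ do not depend on $t$, this is at most $\Delta^{-Cj}$ if $t$ is large enough.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:enclose}.}]
We may assume that $n$ is large. Let $C=C(n)$ tend to infinity so slowly that $C=o(\log n)$ and that the parameter $t$ of Lemma~\ref{lem:late} is $o(\log n)$. We output $X=X_j$ for $j=\lceil4\log_\Delta n/C\rceil$. This takes $r+2Lt+Lj=o(\log n)$ rounds. By Lemma~\ref{lem:late}, a node lies in $\fil_L(X)\setminus X=X_{j+1}\setminus X_j$ with probability at most $n^{-4}$.

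Let $k=k_0+\lceil\log_2(4\log_2n)\rceil$ and $m=kL+1$. A node $v\in\peel^m(X)$ has a neighbor $w\in\peel^{kL}(X)$. By Lemma~\ref{lem:survive}, the set $X\subseteq H$ then contains a fork of depth $k$ at $(v,w)$. By Lemma~\ref{lem:forks}, this has probability at most $\Delta n^{-4}$.
\end{proof}

\section{Characterizing the Sublogarithmic Problems}

We prove the two main implications of Theorem~\ref{thm:main} separately.

\begin{lemma}\label{lem:sufficient}
Condition (d) of Theorem~\ref{thm:main} implies condition (a).
\end{lemma}
\begin{proof}
By the gap theorem, it suffices to give an $o(\log n)$-round algorithm. We run the given local rule on $\T$, and we let $F_0$ be the local set of nodes at which its output is not $(\Sigma',\ell)$-flexible. Let $L=2\ell+2$. Since $53L\le250\ell$, we can compute the set $X$ of Lemma~\ref{lem:enclose}.

The remaining steps take $O(\log\log n\cdot\log^*n)$ rounds. Their correctness at a node only uses \eqref{eq:enclose} within a distance of the same order. Only $n^{1+o(1)}$ nodes of $\T$ are that close to the input tree, and \eqref{eq:enclose} holds at all of them with probability at least $1-1/n$. We may therefore argue as if $\fil_L(X)=X$ and $\peel^m(X)=\emptyset$.

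\subparagraph{Completing Short Paths.}
Let $P$ be a path with at most $3L$ nodes. Suppose that some edges that leave $P$ have prescribed labels from $\Sigma'$. We assume that either there is at most one such edge, or there are two, one at each end of $P$, and $P$ has at least $L$ nodes. We claim that the other edges incident to $P$ can be labeled so that all nodes of $P$ are good.

Indeed, since $3L\,\Delta^{-250\ell}<1$, some labeling of $\T$ is flexible at all nodes of $P$. In this labeling, we absorb the prescribed labels as in Definition~\ref{def:flex}. If there are two, the ends of $P$ are at distance at least $2\ell+1$, so the two modifications affect disjoint sets of nodes.

\subparagraph{Relabeling $X$.}
We erase the labels of all edges that have an endpoint in $X$. Let $K_i=\peel^i(X)$. For $i=m,\dots,1$, we label the remaining edges of the nodes in $K_{i-1}\setminus K_i$. These nodes have degree at most $2$ in $K_{i-1}$, so they induce paths. The edges of such a path that are already labeled are those that lead to $K_i$. There are at most two of them. If there are two, then they are at the ends and all nodes of the path have degree $2$ in $K_{i-1}$. By the definition of $\peel$, the path then has at least $L$ nodes.

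We cut each path with more than $3L$ nodes into segments of between $L$ and $3L$ nodes. This takes $O(\log^*n)$ rounds \cite{Lin92}. We give each cut edge an arbitrary label from $\Sigma'$. The claim above now applies to every segment and to every uncut path. After the last iteration, all nodes of $X$ are good.

\subparagraph{Absorbing the Changes.}
Consider an edge $\{u,v\}$ with $u\in X$ and $v\notin X$. Its new label is in $\Sigma'$, and the original labeling is flexible at $v$ because $F_0\subseteq X$. Let $U(u,v)$ be the set of nodes of $\T(u,v)$ within distance $\ell$ of $v$.

This set is disjoint from $X$, since otherwise $v\in\fil_L(X)$. The sets for two different edges $\{u,v\}$ and $\{u',v'\}$ are also disjoint. This is clear if $u=u'$. If $u\ne u'$, a common node would give a path of length at most $2\ell+2=L$ from $u$ to $u'$ with interior nodes outside $X$. In particular, $\{u,v\}$ is the only edge between $U(u,v)$ and $X$.

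We can thus absorb the new labels in all the sets $U(u,v)$ at once, without changing any edge of a node in $X$. Every node outside $X$ and outside these sets keeps its original labels, and it is good because it is not in $F_0$.
\end{proof}

\begin{lemma}\label{lem:necessary}
Condition (b) of Theorem~\ref{thm:main} implies condition (c).
\end{lemma}
\begin{proof}
Let $C$ be a large absolute constant. For a radius $R$, put $\ell=2R+2$ and $\beta=\Delta^{-(C+3)\ell}$. By Lemma~\ref{lem:rules}, there are arbitrarily large $R$ for which some rule of radius $R$ has error at most $\beta^{|\Sigma|+2}$. Let $p_\sigma$ be the probability that an edge gets the label $\sigma$. There is a $j\in\{1,\dots,|\Sigma|+1\}$ such that no $p_\sigma$ lies in $(\beta^{j+1},\beta^j]$. We set $\Sigma'=\{\sigma:p_\sigma>\beta^j\}$, which is nonempty for large $R$. A node then fails to be good with probability at most $2\Delta|\Sigma|\beta^{j+1}$.

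Fix an edge $\{u,v\}$ and a label $\sigma\in\Sigma'$. Resample the seeds within distance $R$ of $u$ and $v$, conditioned on the event that the edge gets the label $\sigma$. This only changes labels of edges with both endpoints within distance $\ell$ of $v$. The new distribution of all seeds has density at most $\beta^{-j}$ with respect to the original one. So, except with probability $\Delta^{\ell+1}\cdot2\Delta|\Sigma|\beta$, all nodes within distance $\ell$ of $v$ are good afterwards. In this case, the new labels in $\T(u,v)$ give the modification required by Definition~\ref{def:flex}.

We take a union bound over $u$, $\sigma$, and the original labeling. For large $R$, the output fails to be flexible at $v$ with probability at most
\[
4|\Sigma|^2\Delta^{\ell+3}\beta\le\Delta^{-C\ell}.
\]

We now fix such an $R$, together with $\Sigma'$ and $\ell$. The failure event at $v$ depends on the seeds within distance $2\ell$ of $v$, so the dependency degree is at most $\Delta^{4\ell+1}$. Since $C$ is large, the distributed LLL gives an $o(\log n)$-round algorithm whose output is flexible at every node whose ball of radius $\ell+1$ is the same as in $\T$. This requirement is locally checkable. The proof of Lemma~\ref{lem:rules} therefore turns the algorithm into local rules that violate it with arbitrarily small probability.
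\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}.}]
Clearly (a) implies (b), and (c) implies (d). Lemmas~\ref{lem:necessary} and~\ref{lem:sufficient} close the cycle.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:one}.}]
Let $\Sigma'$ be the set of labels that occur in members of $\cB$. Suppose that all nodes within distance $2$ of $v$ satisfy the constraints of $\Pi$. Then the labeling is $(\Sigma',1)$-flexible at $v$ for the problem $\Pi_1$. If $v$ is white, it tolerates one changed label. If $v$ is black, it switches to a configuration that contains the new label, and each of its white neighbors sees at most one change.

A rule of error at most $\Delta^{-253}$ for $\Pi$ thus gives condition (d) for $\Pi_1$ with $\ell=1$. If there is no such rule, then $\Pi$ requires $\Omega(\log n)$ rounds by Lemma~\ref{lem:rules}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:girth}.}]
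Lemma~\ref{lem:rules} gives a rule of some radius $R$ and error $\Delta^{-CR}$, for a large constant $C$. In a graph of girth at least $2R+6$, we attach the missing branches to the nodes of small degree. Every ball of radius $R+2$ is then the same as in $\T$. The violated constraints form an LLL instance of dependency degree at most $\Delta^{2R+3}$, which we solve with the distributed LLL.
\end{proof}

\section{The Explicit Criterion}

The main step towards Theorem~\ref{thm:explicit} is the following lemma. By the entropy inequality, the configurations of the neighbors of a black node are nearly independent. The difficulty is that we need a guarantee for each configuration, including those of small probability. We get it from a multiscale version of the usual transport-entropy argument \cite{Mar96,BG99}.

\begin{lemma}\label{lem:defect}
If $\Pi$ has local rules of arbitrarily small error, then $\defect(\Pi)\le8\sqrt{d\,(1+\ln(d|\cW|))}+1$.
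\end{lemma}
\begin{proof}
Let $\eta=\sqrt{(1+\ln(d|\cW|))/d}$. We may assume that $\eta\le1$, as the defect is at most $d$. Consider a black node. Let $\sigma_1,\dots,\sigma_\delta$ be the labels of its edges, and let $Y=(Y_1,\dots,Y_\delta)$ be the multisets of labels at its neighbors. Take a limit of their joint distributions along a sequence of rules whose error tends to $0$. In the limit, each $Y_i$ is in $\cW$ and the labels form a member of $\cB$. Let $\nu$ be the distribution of $Y$, and let $\mu$ be its marginal. By symmetry, the distribution of $\sigma_i$ given $Y_i=\tau$ is $\tau/d$.

Call $\tau$ \emph{common} if $\mu(\tau)\ge1/(d|\cW|)$, and \emph{rare} otherwise. For a set $S$ of common configurations, let $\pi_S$ fix the members of $S$ and map everything else to a symbol $*$. We apply it to tuples coordinatewise. We have $\Ent(\pi_SY_1)\le\mu(S)(1+\ln(d|\cW|))=d\eta^2\mu(S)$.

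Before taking the limit, apply Lemma~\ref{lem:entropy} as follows. A white node holds the image of its multiset under $\pi_S$, and a black node holds the ordered tuple of the values of its neighbors. In the limit, we obtain $\Ent(\pi_SY_1)\le\Ent(\pi_SY_1)/d+\Ent(\pi_SY)/\delta$. In terms of relative entropy, this gives
\begin{equation}\label{eq:kl}
\mathrm{KL}\bigl(\pi_S\nu\,\big\|\,\pi_S\mu^\delta\bigr)=\delta\Ent(\pi_SY_1)-\Ent(\pi_SY)\le\delta\eta^2\mu(S).
\end{equation}

\subparagraph{Comparing with Independent Configurations.}
Take any vectors $f_\tau\in\mathbb{R}^\Sigma$ for the common $\tau$, and set $f_\tau=0$ for the rare ones. Let $w(\tau)=\lVert f_\tau\rVert_\infty$. Define $\Phi(\tau_1,\dots,\tau_\delta)$ as the maximum of $\sum_if_{\tau_i}(\sigma_i)$ over all tuples of labels that satisfy the black constraint. We claim that
\begin{equation}\label{eq:compare}
\E_\nu\Phi-\E_{\mu^\delta}\Phi\le16\,\delta\eta\,\E_\mu w .
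\end{equation}
For $j\in\mathbb{Z}$, let $S_j=\{\tau:w(\tau)>2^{-j}\}$ and $\pi_j=\pi_{S_j}$. Let $G_j$ be the conditional expectation of $\Phi$ given $\pi_jY$ under $\mu^\delta$. Then $G_j=\E_{\mu^\delta}\Phi$ for very small $j$, and $G_j=\Phi$ for very large $j$.

Condition on $\pi_{j-1}Y$, and let $N$ be the number of coordinates outside $S_{j-1}$. Under $\mu^\delta$, these coordinates of $\pi_jY$ are independent. Each differs from $*$ with probability $p=\mu(S_j\setminus S_{j-1})/(1-\mu(S_{j-1}))$, where we read $0/0$ as $0$. Changing one of them changes $G_j$ by at most $c=2^{2-j}$. When we reveal them one by one, each martingale increment is therefore bounded by $c$ and has conditional variance at most $pc^2$. Since $e^x\le1+x+x^2$ for $|x|\le1$, we get
\[
\E_{\mu^\delta}\exp\Bigl(\frac\eta c(G_j-G_{j-1})-Np\eta^2\Bigr)\le1 .
\]
We also have $\E_\nu[Np]\le\delta\mu(S_j)$. The variational formula for relative entropy and \eqref{eq:kl} now give
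\[
\frac\eta c\,\E_\nu[G_j-G_{j-1}]\le2\delta\eta^2\mu(S_j).
\]
Multiplying by $c/\eta$, summing over $j$, and using $\sum_j2^{2-j}\mu(S_j)\le8\,\E_\mu w$ proves \eqref{eq:compare}.

\subparagraph{Extracting a Strategy.}
Consider the vectors $(x_\tau)_{\tau\text{ common}}$ that arise from strategies with distribution $\mu$. They form a compact convex set. On this set, the maximum of the linear function $\sum_\tau\mu(\tau)\langle f_\tau,x_\tau\rangle$ is $\E_{\mu^\delta}\Phi/\delta$. The limit distribution shows that $\E_\nu\Phi\ge\delta\sum_\tau\mu(\tau)\langle f_\tau,\tau/d\rangle$. By \eqref{eq:compare}, the maximum is thus at least
\[
\sum_\tau\mu(\tau)\bigl(\langle f_\tau,\tau/d\rangle-16\eta\,w(\tau)\bigr).
\]
This is the minimum of the same function on the compact convex set given by $\lVert x_\tau-\tau/d\rVert_1\le16\eta$ for all common $\tau$. No hyperplane strictly separates the two sets, so they intersect. We obtain a strategy with $\dist(d\,x_\tau,\tau)\le8\eta d$ for all common $\tau$.

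Finally, the rare configurations have total probability $\rho\le1/d$. We condition $\mu$ on the common ones. Before applying the map, the black node replaces each of its inputs, independently with probability $\rho$, by a sample from $\mu$ conditioned on being rare. This changes each $x_\tau$ by at most $\rho$ in total variation, so it increases $\dist(d\,x_\tau,\tau)$ by at most $1$.
\end{proof}

The last step uses an observation that we need twice more. The black nodes can privately resample the configurations announced by their neighbors. So if $\xi$ is any random variable coupled with $\tau\sim\mu$, the white nodes can announce $\xi$ instead, and they then receive labels with distribution $\E[x_\tau\mid\xi]$. We call this \emph{coarsening} the strategy.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:explicit}.}]
Let $\theta=\theta^*(\Pi)$. The problem $\Pi_\theta$ has at most $(d+1)^{|\Sigma|}$ white configurations. By Lemmas~\ref{lem:rules} and~\ref{lem:defect}, its defect is $O(\sqrt{d|\Sigma|\log d})$. Coarsening each configuration to a nearest member of $\cW$ shows that $\defect(\Pi)\le\theta+\defect(\Pi_\theta)$. This is the lower bound on $\theta^*(\Pi)$.

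For the upper bound, take a strategy with $\dist(d\,x_\tau,\tau)\le\defect(\Pi)+1$ on the support of $\mu$, and run it as a local rule. A white node that announces $\tau$ receives $d$ independent labels with distribution $x_\tau$. The expected distance between their multiset and $d\,x_\tau$ is at most $\frac12\sum_\sigma\sqrt{d\,x_\tau(\sigma)}\le\frac12\sqrt{d|\Sigma|}$. By the bounded differences inequality, the distance exceeds its expectation by $\sqrt{127\,d\ln\Delta}$ with probability at most $\Delta^{-254}$. All black nodes are satisfied. The rule thus has error at most $\Delta^{-253}$ for $\Pi_{\theta'}$, where
\[
\theta'=\Bigl\lceil\defect(\Pi)+1+\tfrac12\sqrt{d|\Sigma|}+\sqrt{127\,d\ln\Delta}\Bigr\rceil .
\]
Corollary~\ref{cor:one} gives $\theta^*(\Pi)\le\theta'+1$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:binary}.}]
Suppose that the white nodes announce one of two types, with probabilities $p$ and $1-p$. If a black node has $k$ neighbors of the first type, its expected numbers of red edges to the two types can be any point of $P_k$. So the two types can have expected red degrees $a$ and $b$ exactly if $\frac\delta d(pa,(1-p)b)\in P(p)$.

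It remains to show that two types suffice. Take any strategy. Let $Z$ be the expected red degree of a white node given its announcement, and suppose that $Z$ is always within $\theta$ of $W$. If $\E Z$ is within $\theta$ of $W$, we coarsen to a single type. Otherwise, let $a<\E Z<b$ be the nearest points that are within $\theta$ of $W$. Then $Z$ takes no value in $(a,b)$, and so both $a$ and $b$ are convex combinations of $\E[Z\mid Z\le a]$ and $\E[Z\mid Z\ge b]$.

Choose $p$ with $pa+(1-p)b=\E Z$. Mixing the two convex combinations with weights $p$ and $1-p$ gives the right probability to the event $Z\le a$, because the means agree. We obtain a two-valued $\xi$, coupled with the announcement, such that $\E[Z\mid\xi]\in\{a,b\}$. We coarsen the strategy to $\xi$. The last statement of the corollary follows from Theorem~\ref{thm:explicit}.
\end{proof}

\section{Conclusions}

On regular trees, a problem can be solved in $O(\log\log n)$ randomized rounds exactly if its flexible solutions can be approximated in constant time. Up to one label per node, approximability alone decides the matter. Every construction of a local approximation algorithm thus gives an exact $O(\log\log n)$-round algorithm for the $1$-smoothing, whatever its trade-off between radius and error.

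We have not shown that the exact characterization is decidable, and the corresponding question for constant-time solvability is undecidable \cite{Und26}. Our decidable criterion leaves a window of $O(\sqrt{\Delta\log\Delta})$ labels. By Corollary~\ref{cor:one}, narrowing this window to a single label is purely a question about constant-round approximation. It would also be interesting to find a similar characterization for trees with inputs, and for graphs with short cycles, where the independence of disjoint branches is not available.

\end{document}
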